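\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Inverse scattering on hyperbolic space]{Inverse scattering at a fixed energy on hyperbolic space with local data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove identifiability for the fixed-energy inverse scattering problem on hyperbolic space of dimension $n\geq3$. The scattering amplitude at one positive energy, restricted to an arbitrarily small open subset of the sphere at infinity, determines every bounded potential that decays like $e^{-ar}$ with $a>1/2$. No smoothness, symmetry, smallness or compact support is assumed. The same data determine an asymptotically hyperbolic metric in the conformal class of the hyperbolic one. The proof extends the reflection method from flat boundaries to the boundary at infinity.
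\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Hn$, $n\geq3$, be real hyperbolic space, with metric $g_0$, Laplacian $\Delta$, volume element $dp$ and sphere at infinity $S^{n-1}$. Let $r(p)$ be the distance from $p$ to a fixed origin. We fix $k\in\R\setminus\{0\}$ and put
\[
\nu=ik,\qquad s=\frac{n-1}{2}+\nu,\qquad E=s(n-1-s)=\frac{(n-1)^2}{4}+k^2 .
\]
Thus $E$ is an interior point of the continuous spectrum of $-\Delta$. We consider the Schr\"odinger equation
\begin{equation}\label{eq}
(-\Delta-E+V)u=0\quad\text{in }\Hn,
\end{equation}
where $V$ is a measurable complex potential such that
\begin{equation}\label{decay}
|V(p)|\leq Me^{-ar(p)}
\end{equation}
for some $M,a>0$.

The inverse scattering problem at a fixed energy asks whether the scattering amplitude of \eqref{eq} determines $V$. We study it with local data. Waves are sent in from an open set $\Gamma\subset S^{n-1}$, the scattered waves are recorded on the same set, and the rest of the sphere at infinity is inaccessible. These measurements form a set $C^\Gamma_V$, defined in Section \ref{prel}. For real $V$ it is the graph of the scattering amplitude restricted to $\Gamma\times\Gamma$. Our main result is the following.

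\begin{thm}[Identifiability for the potential]\label{main}
Let $n\geq3$, and let $\Gamma\subset S^{n-1}$ be open and nonempty. Let $V_1,V_2$ satisfy \eqref{decay} with some $a>1/2$. If $C^\Gamma_{V_1}=C^\Gamma_{V_2}$, then $V_1=V_2$ almost everywhere in $\Hn$.
\end{thm}

The range $a>1/2$ contains the rate $a=1$, which is the one produced by smooth conformally compact metrics. So the theorem also applies to metrics $g=c^2g_0$, whose local scattering data at the energy $E$ we denote by $C^\Gamma_g$.

\begin{thm}[Identifiability for the conformal factor]\label{metric}
Let $n\geq3$, and let $\Gamma\subset S^{n-1}$ be open and nonempty. Let $g_j=c_j^2g_0$, $j=1,2$, where $c_j\in C^2(\Hn)$ is positive and
\[
|c_j-1|+|\nabla c_j|+|\nabla^2c_j|\leq Me^{-ar}
\]
in the metric $g_0$, for some $a>1/2$. If $C^\Gamma_{g_1}=C^\Gamma_{g_2}$, then $g_1=g_2$.
\end{thm}

In the ball model, every positive $C^2$ function on the closed ball that equals $1$ on the boundary satisfies this hypothesis.

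As far as we know, uniqueness at a fixed energy for general potentials without compact support was open on $\Hn$, even for $\Gamma=S^{n-1}$ and for potentials that are smooth up to the boundary. We do not know whether Theorem \ref{main} holds for $0<a\leq1/2$. We do not treat the case $n=2$, or metrics outside the conformal class of $g_0$.

The proof starts from Isakov's reflection method \cite{Is}, in the form used by Krupchyk, Lassas and Uhlmann \cite{KLU} and by Potenciano-Machado \cite{Po}. One takes a complex geometrical optics (CGO) solution whose weight is invariant under reflection in the inaccessible hyperplane, and subtracts its mirror image. The difference satisfies the boundary condition exactly. The products of a direct and a reflected wave are then removed by the Riemann--Lebesgue lemma. We use the boundary at infinity as the mirror, and this requires three changes.

First, the Dirichlet condition becomes a radiation condition. The single mirror image is replaced by a weighted family of images, see \eqref{green}, and the reflected waves are no longer orthogonal to each other.

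Second, we use the weight $\log|p|$ in the half-space model, with both of its poles in $\Gamma$. The resulting solutions are singular at the poles and have to be replaced by true scattering solutions.

Third, the Riemann--Lebesgue lemma is not available. In the half-space $\{y>0\}$, equation \eqref{eq} becomes a Euclidean Schr\"odinger equation with the potential $(\nu^2-\frac14+V)/y^2$, and $V/y^2$ need not be integrable up to the boundary when $a\leq1$. The interaction of direct and reflected waves then produces a boundary layer that may diverge. We sum the products of our solutions in two different ways that have the same boundary layer, and subtract. What remains is a family of integrals of $V_1-V_2$ over tubes around geodesics.

Several other ingredients are borrowed. Truncating the expansion of a Green function to obtain estimates with a logarithmic weight goes back to Jerison and Kenig \cite{JK}. Logarithmic weights entered the partial data problem in the work of Kenig, Sj\"ostrand and Uhlmann \cite{KSU}. Averaging over the CGO parameter is an idea of Haberman and Tataru \cite{HT}. We also use an addition formula of Xu \cite{Xu}, and we transfer Helgason's support theorem to $\Hn$ through the Klein model, as Kurusa did \cite{Ku}.

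Let us now describe earlier results. In Euclidean space, Novikov \cite{No} proved that one energy determines an exponentially decaying potential in dimension three. Grinevich and Novikov \cite{GN} found rapidly decreasing potentials in the plane that are transparent at one energy. On $\Hn$, compactly supported potentials can be reduced to the theorem of Sylvester and Uhlmann \cite{SU} by conformal flatness. Isozaki \cite{Iz} developed CGO solutions in hyperbolic space and applied them to such perturbations. CGO solutions for related degenerate equations, which correspond to real values of $\nu$, were constructed by Covi and R\"uland \cite{CR}.

For perturbations that reach infinity, Joshi and S\'a Barreto \cite{JSB} showed that one energy gives information on Taylor coefficients at the boundary. Global uniqueness at one energy is known under rigid assumptions, such as the Einstein equation \cite{GSB} or separation of variables \cite{DKN}. For general asymptotically hyperbolic metrics it is known when all energies are used \cite{SB,IK}, also with local data \cite{HSB}.

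There has been much recent progress on the local Calder\'on problem in compact domains, see \cite{UW} and the solution of the smooth anisotropic problem announced in \cite{OA}. The usual reduction of a scattering problem to a compact domain requires the coefficients to agree near infinity. That is not known in advance here.

Below, $C$ denotes a positive constant that may depend on $n,k,a,M$ and on the geodesic chosen in Section \ref{prel}, but not on the parameters $\ell,\tau,L$. We write $C_\tau$ when dependence on $\tau$ is allowed. The symbols $K_0,K_1,\dots$ denote nonzero complex constants that depend only on $n$ and $k$.

Section \ref{prel} defines the data and introduces the reflected waves. Theorem \ref{main} is proved in Section \ref{pot}, and Theorem \ref{metric} in Section \ref{conf}.

\section{Preliminaries: definitions and notation}\label{prel}

Decreasing $a$ if necessary, we assume from now on that $1/2<a\leq1$.

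\subsection{The local scattering data}
In the ball model, the free wave generated by $h\in C^\infty(S^{n-1})$ is
\[
\Po h(p)=\int_{S^{n-1}}\Big(\frac{1-|p|^2}{|p-\omega|^2}\Big)^sh(\omega)\,d\omega .
\]
The standard bound for the ground spherical function gives
\begin{equation}\label{HC}
|\Po h|\leq C\|h\|_{L^\infty}(1+r)e^{-(n-1)r/2}.
\end{equation}
The free outgoing resolvent $R$ has the kernel $G(\cosh d(p,\tilde p))$, where $d$ is the distance and
\begin{equation}\label{green}
G(z)=K_0\int_{-1}^1(z-\xi)^{-s}(1-\xi^2)^{\nu-1/2}\,d\xi,\qquad z>1 .
\end{equation}
This is Euler's integral for the usual hypergeometric expression, see for example \cite{GZ}.

Formula \eqref{green} is our substitute for reflection. In the half-space model, $\cosh d-1$ and $\cosh d+1$ equal $|p-\tilde p|^2/(2y\tilde y)$ and $|p-\tilde p^*|^2/(2y\tilde y)$, where $\tilde p^*$ is the mirror image of $\tilde p$. For $\nu=1/2$ the integral reduces, up to a conformal factor, to the Newtonian kernel minus its image.

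Differentiating \eqref{green} and substituting $1-\xi=zx$, we find
\begin{equation}\label{Gprime}
|G'(1+z)|\leq Cz^{-n/2}\quad(z>0),\qquad \lim_{z\to0^+}z^{n/2}G'(1+z)=K_1 .
\end{equation}
Here $K_1=-sK_02^{\nu-1/2}\Gamma(\nu+\frac12)\Gamma(\frac n2)/\Gamma(s+1)\neq0$.

Let $\X=L^2(\Hn;e^{-ar}dp)$ and $\X^*=L^2(\Hn;e^{ar}dp)$. Then $\Po h\in\X$, and multiplication by $V$ maps $\X$ into $\X^*$. The operator $R:\X^*\to\X$ is bounded; this is well known and also follows from Lemma \ref{res}. A \emph{scattering solution} for $V$ with incident datum $h$ is a function $u\in\X$ such that
\begin{equation}\label{LS}
u=\Po h-R(Vu).
\end{equation}
Its amplitude is the distribution $\mathcal A_u$ on $S^{n-1}$ given by
\[
\langle\mathcal A_u,h'\rangle=\int_{\Hn}Vu\,\Po h'\,dp .
\]
Up to a constant factor, it is the leading coefficient at infinity of the scattered wave $u-\Po h$. We define
\[
C^\Gamma_V=\big\{(h,\mathcal A_u|_\Gamma):\ h\in C_0^\infty(\Gamma),\ u\in\X\text{ solves \eqref{LS}}\big\}.
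\]
For real $V$, equation \eqref{LS} is uniquely solvable, and $h\mapsto\mathcal A_u$ is a constant multiple of the difference between the perturbed and the free scattering operators, see \cite{IK,Ma}. Our proofs do not use this.

If $g=c^2g_0$ and $v=c^{(n-2)/2}$, then $(-\Delta_g-E)u=0$ holds exactly when $vu$ solves \eqref{eq} with the potential
\begin{equation}\label{Vc}
V_c=v^{-1}\Delta v+E(1-c^2).
\end{equation}
Since $v\to1$ at infinity, $u$ and $vu$ have the same leading asymptotics. Accordingly $C^\Gamma_g=C^\Gamma_{V_c}$.

\subsection{Cylindrical coordinates}
Fix a geodesic $\gamma$ with endpoints $\omega_-,\omega_+\in\Gamma$. Pass to a half-space model $\{p=(p',y):y>0\}$ in which $\omega_-=0$ and $\omega_+=\infty$. Write $p=e^t\theta$, where
\[
(t,\theta)\in\M=\R\times S_+,\qquad S_+=\{\theta=(\theta',\theta_n)\in S^{n-1}:\theta_n>0\}.
\]
Then
\[
dp=\theta_n^{-n}\,dt\,d\theta,\qquad \cosh d(p,\tilde p)=\frac{\cosh(t-\tilde t)-\theta'\cdot\tilde\theta'}{\theta_n\tilde\theta_n},\qquad \cosh d(p,\gamma)=\frac1{\theta_n},
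\]
and $e^{-r}$ is comparable to $\theta_n/\cosh t$. The map $t\mapsto-t$ is an isometry that exchanges $\omega_-$ and $\omega_+$. From now on $\|\cdot\|$ is the norm of $L^2(\M;dt\,d\theta)$, or of $L^2(S_+)$ for functions of $\theta$ alone.

We represent a function $u$ on $\Hn$ by $U=\theta_n^{-(n-2)/2}u$, and we put
\[
w(t)=(\cosh t)^{-a/2},\qquad q=\theta_n^{-2}V,\qquad\text{so that}\quad |q|\leq Cw^2\theta_n^{a-2}.
\]
The norm of $u$ in $\X$ is comparable to $\|w\theta_n^{a/2-1}U\|$. The function $R(Vu)$ is represented by $\G(qU)$, where $\G$ is the operator on $\M$ with kernel $(\theta_n\tilde\theta_n)^{-(n-2)/2}G(\cosh d)$.

\subsection{Reflected waves}
For $\ell=0,1,2,\dots$ let
\[
\lambda_\ell=\ell+s,\qquad \Lambda_\ell=\operatorname{Re}\lambda_\ell=\ell+\frac{n-1}2\geq1 .
\]
Let $\B_\ell$ be the set of functions
\[
Y(\theta)=\mathrm{const}\cdot\theta_n^{1/2+\nu}\,P_j^{(\nu,\beta)}(1-2\theta_n^2)\,|\theta'|^m\,\Theta(\theta'/|\theta'|),
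\]
where $m+2j=\ell$ and $\beta=m+\frac{n-3}2$. Here $P_j^{(\nu,\beta)}$ is a Jacobi polynomial, and $\Theta$ runs through a real orthonormal basis of the spherical harmonics of degree $m$ on $S^{n-2}$. The constant is chosen so that $\int_{S_+}Y^2\,d\theta=1$, without complex conjugation. This is possible by \eqref{jacobi} below. For $Y\in\B_\ell$ we also write $\lambda_Y=\lambda_\ell$ and $\Lambda_Y=\Lambda_\ell$.

After division by $\theta_n^{1/2+\nu}$, these are the classical orthogonal polynomials in $\theta'$ for the weight $(1-|\theta'|^2)^\nu$ on the unit ball of $\R^{n-1}$. Xu's addition formula (\cite{Xu}, see also \cite[Section 5.2]{DX}) states that the kernel $\Pi_\ell(\theta,\tilde\theta)=\sum_{Y\in\B_\ell}Y(\theta)Y(\tilde\theta)$ satisfies
\begin{equation}\label{xu}
\Pi_\ell(\theta,\tilde\theta)=K_2\lambda_\ell(\theta_n\tilde\theta_n)^{1/2+\nu}\int_{-1}^1C_\ell^s(\theta'\cdot\tilde\theta'+\xi\theta_n\tilde\theta_n)(1-\xi^2)^{\nu-1/2}\,d\xi,
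\end{equation}
where $C_\ell^s$ is the Gegenbauer polynomial. The formula is proved there for real $\nu>-1/2$, with
\[
K_2^{-1}=s\int_{S_+}\theta_n^{1+2\nu}\,d\theta\int_{-1}^1(1-\xi^2)^{\nu-1/2}\,d\xi .
\]
Both sides are holomorphic in $\operatorname{Re}\nu>-1/2$, so it holds for $\nu=ik$.

We insert the generating function $(1-2z\rho+\rho^2)^{-s}=\sum_\ell C_\ell^s(z)\rho^\ell$, with $\rho=e^{-|t-\tilde t|}$, into \eqref{green}. By \eqref{xu} we obtain
\begin{equation}\label{series}
\G(t,\theta;\tilde t,\tilde\theta)=K_3\sum_{\ell\geq0}\lambda_\ell^{-1}e^{-\lambda_\ell|t-\tilde t|}\,\Pi_\ell(\theta,\tilde\theta),
\end{equation}
with uniform convergence when $|t-\tilde t|$ is bounded away from zero.

\section{Identifiability for the potential}\label{pot}

\subsection{Weighted estimates for the reflected waves}
The sets $\B_\ell$ are not orthogonal to each other for the Hermitian product. The next lemma shows that the projections $\Pi_\ell$ are nevertheless uniformly bounded, and it limits their concentration near the boundary.

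\begin{lem}\label{modes}
Let $0<\delta\leq1$ and $0<\kappa<1$. Every $Y\in\B_\ell$ satisfies
\begin{equation}\label{cluster}
\|Y\|\leq C,\qquad \|\theta_n^{-\kappa}Y\|^2\leq C(\kappa)\Lambda_\ell^\kappa .
\end{equation}
Moreover,
\begin{equation}\label{weyl}
\sum_{Y\in\B_\ell}\int_{\{\theta_n<\delta\}}|Y|^2\,d\theta\leq C\delta\Lambda_\ell^{n-2}.
\end{equation}
\end{lem}

\begin{proof}
We drop the index $\ell$ and write $\theta_n=\sin\varphi$. Then $Y$ is a multiple of $(\cos\varphi)^{-(n-2)/2}\psi(\varphi)\Theta$, where
\[
\psi(\varphi)=(\sin\varphi)^{1/2+\nu}(\cos\varphi)^{1/2+\beta}P_j^{(\nu,\beta)}(\cos2\varphi),\qquad 0<\varphi<\pi/2 .
\]
Note that $\lambda=2j+\nu+\beta+1$. We use three classical identities \cite[Chapter IV]{Sz}, which extend to complex $\nu$ by analyticity:
\begin{gather}
\psi''+\Big(\lambda^2-\frac{\nu^2-1/4}{\sin^2\varphi}-\frac{\beta^2-1/4}{\cos^2\varphi}\Big)\psi=0,\label{ode}\\
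\psi_0:=P_j^{(\nu,\beta)}(1)=\frac{\Gamma(j+\nu+1)}{j!\,\Gamma(\nu+1)},\qquad
\int_0^{\pi/2}\psi^2=\frac{\Gamma(j+\nu+1)\Gamma(j+\beta+1)}{2\lambda\,j!\,\Gamma(j+\beta+\nu+1)}.\label{jacobi}
\end{gather}

Since $\nu^2$ is real, \eqref{ode} gives $(\operatorname{Im}\bar\psi\psi')'=-2k\Lambda|\psi|^2$. The function $\operatorname{Im}\bar\psi\psi'$ tends to $k|\psi_0|^2$ at $0$ and to $0$ at $\pi/2$. Hence
\begin{equation}\label{flux}
|\psi_0|^2=2\Lambda\int_0^{\pi/2}|\psi|^2 .
\end{equation}
From \eqref{jacobi}, \eqref{flux} and the inequality $|\Gamma(x+ik)|\leq\Gamma(x)$ for $x>0$, we get
\[
\|Y\|^2=\frac{\int|\psi|^2}{|\int\psi^2|}
=\frac{|\lambda|}{\Lambda|\Gamma(\nu+1)|^2}\,\frac{|\Gamma(j+1+\nu)|}{\Gamma(j+1)}\,\frac{|\Gamma(j+\beta+1+\nu)|}{\Gamma(j+\beta+1)}\leq C .
\]

Next let $\eta=(\Lambda^2-\beta^2)^{1/2}$, so that $(2j+1)\Lambda\leq\eta^2\leq\Lambda^2$. Put
\[
\varphi_0=\frac1{2\eta},\qquad\varphi_1=\frac{\eta}{2\Lambda},\qquad\text{so that}\quad\varphi_0\leq\varphi_1\leq\frac12 .
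\]
On $(0,\varphi_1]$, equation \eqref{ode} reads
\[
\psi''+\Big(\Omega-\frac{\nu^2-1/4}{\varphi^2}\Big)\psi=Q\psi,\qquad \Omega=\eta^2-\beta^2\tan^2\varphi,\qquad |Q|\leq C\Lambda .
\]
On this interval $\Omega$ is nonincreasing and $\eta^2/2\leq\Omega\leq\eta^2$.

On $(0,\varphi_0]$ the function $\phi=\varphi^{-1/2-\nu}\psi$ satisfies
\[
(\varphi^{1+2\nu}\phi')'=\varphi^{1+2\nu}(Q-\Omega)\phi,\qquad\phi(0)=\psi_0,\qquad\phi'(0)=0 .
\]
Thus $|\phi'(\varphi)|\leq C\eta^2\varphi\sup_{[0,\varphi]}|\phi|$. Gronwall's inequality gives $|\phi|\leq C|\psi_0|$ and $|\phi'|\leq C\eta|\psi_0|$ there.

Consequently $H=|\psi'|^2+\Omega|\psi|^2$ satisfies $H(\varphi_0)\leq C\eta|\psi_0|^2$. On $[\varphi_0,\varphi_1]$ we have
\[
H'\leq C\eta^{-1}(\Lambda+\varphi^{-2})H,\qquad\int_{\varphi_0}^{\varphi_1}\eta^{-1}(\Lambda+\varphi^{-2})\,d\varphi\leq C .
\]
It follows that $|\psi|^2\leq C|\psi_0|^2\min(\varphi,\eta^{-1})$ on all of $(0,\varphi_1]$. Together with \eqref{flux} and $\|Y\|\leq C$, this proves
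\begin{equation}\label{mass}
\int_{\{\theta_n<\delta\}}|Y|^2\,d\theta\leq C\min\big(\Lambda\delta^2,\ \Lambda\delta/\eta\big)
\end{equation}
when $\delta\leq\sin\varphi_1$. For larger $\delta$ the minimum is bounded below, so \eqref{mass} follows from $\|Y\|\leq C$.

Summing $\delta^{-2\kappa}\min(1,\Lambda\delta^2)$ over dyadic $\delta$ gives the second bound in \eqref{cluster}. Finally, at most $C\Lambda^{n-3}$ elements of $\B_\ell$ share a given index $j$, and
\[
\sum_{0\leq j\leq\ell/2}\big((2j+1)\Lambda\big)^{-1/2}\leq C .
\]
So \eqref{weyl} follows from the second bound in \eqref{mass}.
\end{proof}

We now fix $\kappa$ with
\begin{equation}\label{kappa}
\tfrac32-a<\kappa<1,
\end{equation}
which is possible because $a>1/2$. Since $a\leq1$, we also have $\kappa>1-a/2$. The large parameter will be $\tau=\Lambda_\ell+\frac18$ with $\ell\geq1$. We associate with it the weight
\[
\sigma(\theta)=\min(1,\tau^{1/2}\theta_n)^\kappa,
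\]
which satisfies
\begin{equation}\label{sigma}
\sigma^2\theta_n^{a-2}\leq\tau^{1-a/2}.
\end{equation}
For $Y\in\bigcup_i\B_i$ we put
\[
e_Y(t,\theta)=e^{-\lambda_Yt}Y(\theta),\qquad \m_Y(g)=K_3\lambda_Y^{-1}\int_\M e^{\lambda_Yt}Yg\,dt\,d\theta,
\]
and we define the truncated Green operator
\[
\G_\tau g=\G g-\sum_{\Lambda_Y<\tau}\m_Y(g)\,e_Y .
\]

\begin{lem}\label{res}
For every $\kappa'\in(0,1)$, the operator $\theta_n^{-\kappa'}\G\,\theta_n^{-\kappa'}$ is bounded on $L^2(\M)$. If $\sigma g$ and $e^{\tau t}\sigma g$ belong to $L^2(\M)$, then
\begin{equation}\label{carleman}
\|e^{\tau t}\sigma^{-1}\G_\tau g\|\leq C\,\frac{\log\tau}{\tau}\,\|e^{\tau t}\sigma g\| .
\end{equation}
\end{lem}

\begin{proof}
Distinct elements of $\B_i$ have orthogonal factors $\Theta$. Hence, for a positive weight $\varpi$ depending only on $\theta_n$, the norm of $\varpi\Pi_i\varpi$ on $L^2(S_+)$ equals $\max_{Y\in\B_i}\|\varpi Y\|^2$.

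By \eqref{cluster} and Young's inequality in $t$, the $i$-th term of \eqref{series}, multiplied on both sides by $\theta_n^{-\kappa'}$, has operator norm at most $C\Lambda_i^{\kappa'-2}$. These norms are summable. To see that the sum is the operator $\G$, replace $|t-\tilde t|$ by $|t-\tilde t|+\eps$ in \eqref{series}, test against compactly supported functions and let $\eps\to0$. The kernel converges by dominated convergence, since $|G(\cosh d)|\leq Cd^{2-n}$ for small $d$. This proves the first assertion.

With $T=t-\tilde t$, the $i$-th term of $e^{\tau t}\G_\tau e^{-\tau t}$ has the kernel
\[
K_3\lambda_i^{-1}e^{\tau T}\big(e^{-\lambda_i|T|}-\mathbf 1_{\{\Lambda_i<\tau\}}e^{-\lambda_iT}\big)\,\Pi_i .
\]
When $\Lambda_i<\tau$, the bracket vanishes for $T\geq0$. In both cases the scalar factor has norm at most $C(\Lambda_i|\Lambda_i-\tau|)^{-1}$ in $L^1(dT)$. Since $\sigma^{-2}\leq1+\tau^{-\kappa}\theta_n^{-2\kappa}$, we deduce from \eqref{cluster} that the constant in \eqref{carleman} is at most
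\[
C\sum_{i\geq0}\frac{1+(\Lambda_i/\tau)^\kappa}{\Lambda_i|\Lambda_i-\tau|}\leq C\,\frac{\log\tau}{\tau}.
\]
Here we used $|\Lambda_i-\tau|\geq1/8$ and $\kappa<1$.
\end{proof}

The choice $\kappa'=1-a/2$ gives the boundedness of $R:\X^*\to\X$.

\subsection{From infinity to the interior}

\begin{lem}\label{identity}
Assume that $C^\Gamma_{V_1}=C^\Gamma_{V_2}$. For $j=1,2$, let $u_j$ be a scattering solution for $V_j$ with incident datum $h_j\in C_0^\infty(\Gamma)$. Then
\[
\int_{\Hn}(V_1-V_2)u_1u_2\,dp=\int_\M(V_1-V_2)\theta_n^{-2}U_1U_2\,dt\,d\theta=0 .
\]
\end{lem}

\begin{proof}
Using \eqref{LS} twice and the symmetry of the kernel of $R$, we get
\begin{align*}
\int V_1u_1\,\Po h_2&=\int V_1u_1u_2+\int R(V_1u_1)\,V_2u_2\\
&=\int(V_1-V_2)u_1u_2+\int V_2u_2\,\Po h_1 .
\end{align*}
By hypothesis there is a scattering solution $\tilde u$ for $V_2$, with incident datum $h_1$, such that $\int V_2\tilde u\,\Po h_2=\int V_1u_1\,\Po h_2$. The same computation, with $(V_2,\tilde u)$ in place of $(V_1,u_1)$, gives $\int V_2\tilde u\,\Po h_2=\int V_2u_2\,\Po h_1$. Subtracting the two identities proves the lemma.
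\end{proof}

\subsection{CGO solutions with incident data supported in $\Gamma$}
The waves $e_Y$ are singular at $\omega_-$. We first replace them by free waves with smooth incident data. In the half-space model, the free waves generated away from $\omega_+$ are represented by the functions
\begin{equation}\label{free}
Z(t,\theta)=\theta_n^{-(n-2)/2}\int_{\R^{n-1}}\Big(\frac{y}{|p'-b|^2+y^2}\Big)^sh(b)\,db,\qquad h\in C_0^\infty(\R^{n-1}).
\end{equation}
The incident datum on the sphere is $h$, transported by the M\"obius map and multiplied by a smooth nonvanishing factor. By \eqref{HC},
\begin{equation}\label{Zbound}
\theta_n^{-\kappa'}Z\in L^2(\M)\qquad\text{for every }\kappa'<1 .
\end{equation}

\begin{lem}\label{multipole}
Let $Y\in\B_i$, and let $J\geq i$ be an integer. There is $h\in C_0^\infty(\{|b|<1/2\})$ such that the function $Z=Z_Y$ in \eqref{free} satisfies
\[
|Z_Y-e_Y|\leq C(Y,J)\,\theta_n^{1/2}e^{-Jt}\qquad\text{for }t\geq0 .
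\]
\end{lem}

\begin{proof}
Let $\Theta$ be the spherical harmonic occurring in $Y$. Take $h(\rho\omega)=\chi(\rho)\Theta(\omega)$ with $\chi\in C_0^\infty((1/4,1/2))$. For $t\geq0$, the generating function of the Gegenbauer polynomials gives
\[
Z=\theta_n^{1/2+\nu}\sum_{i'\geq0}e^{-\lambda_{i'}t}\int\chi(\rho)\rho^{i'+n-2}\,d\rho\int_{S^{n-2}}C_{i'}^s(\theta'\cdot\omega)\Theta(\omega)\,d\omega .
\]
Divide \eqref{xu} by $\tilde\theta_n^{1/2+\nu}$, let $\tilde\theta\to(\omega,0)$, and integrate against $\Theta(\omega)$. Since $\psi_0\neq0$ in \eqref{jacobi}, we find that
\[
\theta_n^{1/2+\nu}\int_{S^{n-2}}C_i^s(\theta'\cdot\omega)\Theta(\omega)\,d\omega
\]
is a nonzero multiple of $Y$.

The powers of $\rho$ are linearly independent. So we can choose $\chi$ such that the term $i'=i$ equals $e_Y$ and all other terms with $i'\leq J$ vanish. The remaining terms satisfy the required bound, because $\sup_{[-1,1]}|C^s_{i'}|$ grows at most polynomially in $i'$.
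\end{proof}

For $Y\in\B_\ell$ and $\tau=\Lambda_\ell+\frac18$ we put
\[
N(Y)=\|\sigma\theta_n^{a-2}Y\| .
\]
This number is positive, and it is finite by \eqref{kappa}.

\begin{prop}\label{cgo}
Let $V$ satisfy \eqref{decay}. There is $\ell_0$ with the following property. For $\ell\geq\ell_0$ and $Y\in\B_\ell$, there are scattering solutions for $V$, with incident data in $C_0^\infty(\Gamma)$, whose representatives $U^\pm$ satisfy
\begin{equation}\label{cgoest}
\big\|w\,e^{\mp\tau t}\sigma^{-1}\big(U^\pm-e^{\pm\lambda_\ell t}Y\big)\big\|\leq C\,\frac{\log\tau}{\tau}\,N(Y).
\end{equation}
\end{prop}

\begin{proof}
By the symmetry $t\mapsto-t$ it is enough to construct $U^-$. We fix $\ell$ and $Y$, and introduce a second parameter $L$, which will be large depending on them.

For each $X\in\bigcup_{i\leq\ell}\B_i$, take $Z_X$ from Lemma \ref{multipole} with $J\geq\tau+1$. Put
\[
Z_X^L(t,\theta)=e^{\lambda_XL}Z_X(t+L,\theta),\qquad W(t)=e^{\tau\max(t,-L)} .
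\]
Then $Z_X^L$ is a free wave generated in $\{|b|<e^{-L}\}$, and this set lies in $\Gamma$ for large $L$. Define
\[
D_X^L=WZ_X^L-\mathbf 1_{\{t\geq-L\}}e^{\tau t}e_X,
\]
so that $D_X^L(t,\theta)=e^{(\lambda_X-\tau)L}D_X^0(t+L,\theta)$. By \eqref{Zbound} and Lemma \ref{multipole}, $\theta_n^{-\kappa'}D_X^0\in L^2(\M)$ for every $\kappa'<1$. Since $w$ tends to zero at infinity, dominated convergence gives
\begin{equation}\label{D}
e^{(\tau-\Lambda_X)L}\,\|w\,\theta_n^{-\kappa'}D_X^L\|\longrightarrow0\qquad(L\to\infty,\ \kappa'<1).
\end{equation}

For $g$ with $W\sigma g\in L^2(\M)$, let
\[
\G^Lg=\G g-\sum_{\Lambda_X<\tau}\m_X(g)Z_X^L .
\]
Directly from the definitions,
\begin{equation}\label{split}
W\G^Lg=\mathbf 1_{\{t\geq-L\}}e^{\tau t}\G_\tau g+\mathbf 1_{\{t<-L\}}e^{-\tau L}\G g-\sum_{\Lambda_X<\tau}\m_X(g)D_X^L .
\end{equation}
We multiply \eqref{split} by $w\sigma^{-1}$ and estimate the three terms.

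The first term is controlled by \eqref{carleman}, because $w\leq1$ and $e^{\tau t}\leq W$.

By Lemma \ref{res} and $e^{-\tau L}\leq W$, the second term has norm at most $C_\tau w(L)\|W\sigma g\|$.

For the third term, the Cauchy--Schwarz inequality and $0<\Lambda_X<\tau$ give
\[
|\m_X(g)|\leq C_\tau\|e^{\Lambda_Xt}W^{-1}\|_{L^2(\R)}\|W\sigma g\|\leq C_\tau e^{(\tau-\Lambda_X)L}\|W\sigma g\| .
\]
By \eqref{D}, its norm is $o(1)\|W\sigma g\|$ as $L\to\infty$, uniformly in $g$.

Therefore, for all sufficiently large $L$,
\begin{equation}\label{GL}
\|wW\sigma^{-1}\G^Lg\|\leq C\,\frac{\log\tau}{\tau}\,\|W\sigma g\| .
\end{equation}

We look for $U^-=Z_Y^L+\mathfrak r$, where
\begin{equation}\label{fixed}
\mathfrak r=-\G^L(qZ_Y^L)-\G^L(q\,\mathfrak r).
\end{equation}
By \eqref{sigma} we have $\|W\sigma q\,\mathfrak r\|\leq C\tau^{1-a/2}\|wW\sigma^{-1}\mathfrak r\|$. So \eqref{GL} shows that $\mathfrak r\mapsto\G^L(q\,\mathfrak r)$ has norm at most $C\tau^{-a/2}\log\tau$ with respect to $\|wW\sigma^{-1}\cdot\|$. We choose $\ell_0$ so that this is at most $1/2$ for $\ell\geq\ell_0$.

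Next, $|e^{\tau t}e_Y|=e^{t/8}|Y|$, and $we^{\pm t/8}\in L^2(\R)$. Using \eqref{D} and $\sigma\theta_n^{a-2}\leq C_\tau\theta_n^{-1/2}$, we obtain, as $L\to\infty$,
\[
\|W\sigma qZ_Y^L\|\leq CN(Y)+o(1),\qquad \|we^{\tau t}\sigma^{-1}(Z_Y^L-e_Y)\|=o(1).
\]
Hence, for large $L$, equation \eqref{fixed} has a solution with
\[
\|wW\sigma^{-1}\mathfrak r\|\leq C\,\frac{\log\tau}{\tau}\,N(Y),
\]
and \eqref{cgoest} holds.

It remains to check that $U^-$ is a scattering solution. It represents a function in $\X$, by \eqref{Zbound}, \eqref{sigma} and $W\geq e^{-\tau L}$. Equation \eqref{fixed} says that
\[
U^-=\Big(Z_Y^L+\sum_{\Lambda_X<\tau}\m_X(qU^-)Z_X^L\Big)-\G(qU^-).
\]
The bracket is a finite combination of free waves with incident data in $C_0^\infty(\Gamma)$. So this is \eqref{LS}.
\end{proof}

\subsection{A tube identity for the potentials}
Let $f=V_1-V_2$. Since $|f|\leq Cw^2\theta_n^a$, we have $f\in L^1(\M;dt\,d\theta)$.

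\begin{prop}\label{tube}
Assume that $C^\Gamma_{V_1}=C^\Gamma_{V_2}$. Then
\[
\int_\M f(t,\theta)\,\Phi(\theta_n)\,dt\,d\theta=0\qquad\text{for every }\Phi\in C([0,1]).
\]
\end{prop}

\begin{proof}
For $Y\in\B_\ell$ let
\[
I_Y=\int_\M f\,\theta_n^{-2}Y^2\,dt\,d\theta .
\]
This integral converges absolutely, because $|Y|^2=O(\theta_n)$. The proof has three steps.

\medskip
\noindent\emph{Step 1: the numbers $I_Y$ are small on average.}
Let $\ell$ be large. Take from Proposition \ref{cgo} the solution $U_1=e^{-\lambda_\ell t}Y+\mathfrak r_1$ for $V_1$ and the solution $U_2=e^{\lambda_\ell t}Y+\mathfrak r_2$ for $V_2$. Lemma \ref{identity} gives
\[
-I_Y=\int_\M f\theta_n^{-2}\big(e^{\lambda_\ell t}Y\mathfrak r_1+e^{-\lambda_\ell t}Y\mathfrak r_2+\mathfrak r_1\mathfrak r_2\big).
\]
The first term is bounded by
\[
C\,\|we^{-t/8}\sigma\theta_n^{a-2}Y\|\;\|we^{\tau t}\sigma^{-1}\mathfrak r_1\|\leq C\,\frac{\log\tau}{\tau}\,N(Y)^2,
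\]
and the second is bounded in the same way. By \eqref{sigma}, the third is at most $C\tau^{1-a/2}(\tau^{-1}\log\tau)^2N(Y)^2$. Thus
\[
|I_Y|\leq C\tau^{-1}\log\tau\,N(Y)^2 .
\]

We now decompose dyadically in $\theta_n$ and use \eqref{weyl}:
\[
\sum_{Y\in\B_\ell}N(Y)^2\leq C\Lambda_\ell^{n-2}\sum_{\delta=1,\frac12,\frac14,\dots}\delta^{2a-3}\min(1,\tau^{1/2}\delta)^{2\kappa}\leq C\Lambda_\ell^{n-2}\tau^{3/2-a}.
\]
In the last inequality we used $2a-3<0<2a-3+2\kappa$, see \eqref{kappa}. Since $a>1/2$, we conclude that
\begin{equation}\label{average}
\sum_{Y\in\B_\ell}|I_Y|\leq C\ell^{n-2}\,\ell^{1/2-a}\log\ell=o(\ell^{n-2})\qquad(\ell\to\infty).
\end{equation}

\medskip
\noindent\emph{Step 2: summation over the reflected waves.}
Let $\alpha\in[0,\pi]$. The mean of a spherical harmonic $\Theta$ over $\{\tilde\omega\in S^{n-2}:\omega\cdot\tilde\omega=\cos\alpha\}$ equals $\mu(\alpha)\Theta(\omega)$. The factor $\mu(\alpha)$ depends only on the degree, and $|\mu(\alpha)|\leq1$. We write $\mu_Y(\alpha)$ for the factor that belongs to $Y$.

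In \eqref{series} take $|t-\tilde t|=T>0$, $\theta=(|\theta'|\omega,\theta_n)$ and $\tilde\theta=(|\theta'|\tilde\omega,\theta_n)$. Averaging over $\tilde\omega$ as above, we get
\[
\theta_n^{2-n}\,G\Big(\frac{\cosh T-\cos\alpha}{\theta_n^2}+\cos\alpha\Big)=K_3\sum_{\ell\geq0}\lambda_\ell^{-1}e^{-\lambda_\ell T}\sum_{Y\in\B_\ell}\mu_Y(\alpha)Y(\theta)^2 .
\]
Multiply by $f\theta_n^{-2}$ and integrate over $\M$. Termwise integration is justified by \eqref{cluster} with the exponent $1-a/2$. By \eqref{average} and $n\geq3$, we obtain, uniformly in $\alpha$,
\begin{equation}\label{trace}
\int_\M f\,G\Big(\frac{\cosh T-\cos\alpha}{\theta_n^2}+\cos\alpha\Big)\theta_n^{-n}\,dt\,d\theta=o(T^{2-n})\qquad(T\to0^+).
\end{equation}

\medskip
\noindent\emph{Step 3: cancellation of the boundary layer.}
Fix $\varrho\in[0,1)$. For small $\eps>0$, choose $T$ and $\alpha$ by
\[
\cosh T=1+(1-\varrho)\eps,\qquad\cos\alpha=1-\varrho\eps .
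\]
Then \eqref{trace} becomes
\[
S(\eps,\varrho):=\int_\M f\,G\big(1+\eps(\theta_n^{-2}-\varrho)\big)\,\theta_n^{-n}\,dt\,d\theta=o\big(\eps^{(2-n)/2}\big).
\]
The leading behaviour of the integrand near $\theta_n=0$ does not depend on $\varrho$. We therefore consider the difference
\[
\eps^{\frac{n-2}2}\big(S(\eps,0)-S(\eps,\varrho)\big)=\int_0^\varrho\!\!\int_\M f\,\eps^{\frac n2}G'\big(1+\eps(\theta_n^{-2}-\varrho')\big)\,\theta_n^{-n}\,dt\,d\theta\,d\varrho' .
\]
The left side tends to zero as $\eps\to0$. By \eqref{Gprime}, the integrand on the right is bounded by $C(1-\varrho)^{-n/2}|f|$, and it converges to $K_1f\,(1-\varrho'\theta_n^2)^{-n/2}$. We pass to the limit and differentiate in $\varrho$. This gives
\[
\int_\M f\,(1-\varrho\theta_n^2)^{-n/2}\,dt\,d\theta=0,\qquad0\leq\varrho<1 .
\]
Expanding in powers of $\varrho$, we find $\int_\M f\theta_n^{2i}\,dt\,d\theta=0$ for every integer $i\geq0$. The Weierstrass approximation theorem completes the proof.
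\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $\eps>0$ let $F=e^{\eps\Delta}f$. The heat kernel $H_\eps$ of $\Hn$ is a function of the distance, and it decays faster than every exponential. Hence $|F|\leq C(\eps)e^{-ar}$. Moreover $F$ is real analytic on $\Hn$, since solutions of the heat equation of an analytic metric are analytic in the space variables.

Let $\gamma$ be any geodesic with both endpoints in $\Gamma$, and use the cylindrical coordinates associated with it. By Fubini's theorem,
\[
\int_\gamma F=\int_{\Hn}f(p)\Big(\int_\gamma H_\eps\big(d(p,\cdot)\big)\Big)dp .
\]
The inner integral depends only on $d(p,\gamma)$, and therefore only on $\theta_n$. It is continuous, and it is $O(\theta_n^i)$ for every $i$. Since $dp=\theta_n^{-n}dt\,d\theta$, Proposition \ref{tube} yields
\begin{equation}\label{xray}
\int_\gamma F=0 .
\end{equation}

We pass to the Klein model $\{z\in\R^n:|z|<1\}$, in which $1-|z|^2=(\cosh r)^{-2}$. Geodesics are chords. Along each chord, hyperbolic arc length is a constant multiple of $(1-|z|^2)^{-1}$ times Euclidean arc length. Let
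\[
\widetilde F(z)=(1-|z|^2)^{-1}F(z)\quad\text{for }|z|<1,\qquad\widetilde F(z)=0\quad\text{otherwise}.
\]
Then $|\widetilde F|\leq C(\eps)(1-|z|^2)^{a/2-1}$ in the ball, so $\widetilde F\in L^1(\R^n)$.

Choose a unit vector $\mathbf e$ and a number $b\in(0,1)$ such that the cap $\{\omega\in S^{n-1}:\omega\cdot\mathbf e>b\}$ lies in $\Gamma$. Let
\[
\mathcal K=\{z:|z|\leq1,\ z\cdot\mathbf e\leq b\}.
\]
A line that misses $\mathcal K$ either misses the open ball or has both of its endpoints in the cap. By \eqref{xray}, $\widetilde F$ has integral zero over every such line.

Convolve $\widetilde F$ with a mollifier supported in a ball of radius $\delta$. The result has integral zero over every line at distance greater than $\delta$ from $\mathcal K$, and hence over every such hyperplane.

Helgason's support theorem \cite[Chapter I, Corollary 2.8]{He} gives the following. If a function in $C_0^\infty(\R^n)$ has integral zero over all hyperplanes that miss a compact convex set, then it is supported in that set. We apply this and let $\delta\to0$. It follows that $F=0$ on the nonempty open set $\{|z|<1,\ z\cdot\mathbf e>b\}$.

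By analyticity, $F=0$ on all of $\Hn$. Since $e^{\eps\Delta}f\to f$ in the sense of distributions as $\eps\to0$, we conclude that $V_1=V_2$. \qed

\section{Identifiability for the conformal factor}\label{conf}

\subsection{Proof of Theorem \ref{metric}}
The potentials $V_{c_1}$ and $V_{c_2}$ defined by \eqref{Vc} satisfy \eqref{decay}. By Theorem \ref{main} they coincide. With $v_j=c_j^{(n-2)/2}$, this means that
\[
v_1\Delta v_2-v_2\Delta v_1=Ev_1v_2\,(c_2^2-c_1^2).
\]
The quotient $\rho=v_2/v_1$ is positive and of class $C^2$, and it tends to $1$ at infinity. It satisfies
\[
\operatorname{div}(v_1^2\nabla\rho)=E\,v_1^2c_1^2\,\rho\,\big(\rho^{4/(n-2)}-1\big).
\]
Suppose that $\sup\rho>1$. Then the supremum is attained. At a maximum point the left side is nonpositive, while the right side is positive because $E>0$. This is a contradiction. The same argument at a minimum point excludes $\inf\rho<1$. Therefore $\rho=1$, and $g_1=g_2$. \qed

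\begin{thebibliography}{99}

\bibitem{CR} G. Covi and A. R\"uland, \emph{On some partial data Calder\'on type problems with mixed boundary conditions}, J. Differential Equations 288 (2021).

\bibitem{DKN} T. Daud\'e, N. Kamran and F. Nicoleau, \emph{Inverse scattering at fixed energy on asymptotically hyperbolic Liouville surfaces}, Inverse Problems 31 (2015).

\bibitem{DX} C. F. Dunkl and Y. Xu, \emph{Orthogonal polynomials of several variables}, second edition, Cambridge University Press, 2014.

\bibitem{GN} P. G. Grinevich and R. G. Novikov, \emph{Transparent potentials at fixed energy in dimension two. Fixed-energy dispersion relations for the fast decaying potentials}, Comm. Math. Phys. 174 (1995).

\bibitem{GSB} C. Guillarmou and A. S\'a Barreto, \emph{Inverse problems for Einstein manifolds}, Inverse Probl. Imaging 3 (2009).

\bibitem{GZ} L. Guillop\'e and M. Zworski, \emph{Polynomial bounds on the number of resonances for some complete spaces of constant negative curvature near infinity}, Asymptotic Anal. 11 (1995).

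\bibitem{HT} B. Haberman and D. Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. 162 (2013).

\bibitem{He} S. Helgason, \emph{The Radon transform}, second edition, Birkh\"auser, 1999.

\bibitem{HSB} R. Hora and A. S\'a Barreto, \emph{Inverse scattering with partial data on asymptotically hyperbolic manifolds}, Anal. PDE 8 (2015).

\bibitem{Is} V. Isakov, \emph{On uniqueness in the inverse conductivity problem with local data}, Inverse Probl. Imaging 1 (2007).

\bibitem{Iz} H. Isozaki, \emph{Inverse spectral problems on hyperbolic manifolds and their applications to inverse boundary value problems in Euclidean space}, Amer. J. Math. 126 (2004).

\bibitem{IK} H. Isozaki and Y. Kurylev, \emph{Introduction to spectral theory and inverse problem on asymptotically hyperbolic manifolds}, MSJ Memoirs 32, 2014.

\bibitem{JK} D. Jerison and C. E. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. 121 (1985).

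\bibitem{JSB} M. S. Joshi and A. S\'a Barreto, \emph{Inverse scattering on asymptotically hyperbolic manifolds}, Acta Math. 184 (2000).

\bibitem{KSU} C. E. Kenig, J. Sj\"ostrand and G. Uhlmann, \emph{The Calder\'on problem with partial data}, Ann. of Math. 165 (2007).

\bibitem{KLU} K. Krupchyk, M. Lassas and G. Uhlmann, \emph{Inverse problems with partial data for a magnetic Schr\"odinger operator in an infinite slab and on a bounded domain}, Comm. Math. Phys. 312 (2012).

\bibitem{Ku} \'A. Kurusa, \emph{Support theorems for totally geodesic Radon transforms on constant curvature spaces}, Proc. Amer. Math. Soc. 122 (1994).

\bibitem{Ma} R. Mazzeo, \emph{Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds}, Amer. J. Math. 113 (1991).

\bibitem{No} R. G. Novikov, \emph{The inverse scattering problem at fixed energy for the three-dimensional Schr\"odinger equation with an exponentially decreasing potential}, Comm. Math. Phys. 161 (1994).

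\bibitem{OA} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem{Po} L. Potenciano-Machado, \emph{Optimal stability estimates for a magnetic Schr\"odinger operator with local data}, arXiv preprint, 2016.

\bibitem{SB} A. S\'a Barreto, \emph{Radiation fields, scattering, and inverse scattering on asymptotically hyperbolic manifolds}, Duke Math. J. 129 (2005).

\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987).

\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal polynomials}, fourth edition, American Mathematical Society, 1975.

\bibitem{UW} G. Uhlmann and Y. Wang, \emph{The partial data Calder\'on problem in dimension three}, arXiv:2606.10247.

\bibitem{Xu} Y. Xu, \emph{Summability of Fourier orthogonal series for Jacobi weight on a ball in $\R^d$}, Trans. Amer. Math. Soc. 351 (1999).

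\end{thebibliography}

\end{document}
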